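\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}\newcommand{\cZ}{\mathcal Z}\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}\newcommand{\cJ}{\mathcal J}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cA}{\mathcal A}\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}
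\newcommand{\be}{\mathbf e}\newcommand{\bZ}{\mathbf Z}\newcommand{\sT}{\mathsf T}
\newcommand{\dx}{\partial_x}\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}\newcommand{\dl}{\delta}\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}\newcommand{\kk}{\kappa}\newcommand{\s}{\sigma}
\newcommand{\ta}{\theta}\newcommand{\G}{\Gamma}\newcommand{\z}{\zeta}
\newcommand{\les}{\lesssim}\newcommand{\ft}{\widehat}\newcommand{\cj}{\overline}
\newcommand{\ind}{\mathbf 1}\newcommand{\od}{\mathrm{od}}\newcommand{\HS}{\mathit{HS}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Stochastic NLS with space-time white noise]
{Global strong solutions of the stochastic nonlinear Schr\"odinger equation
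with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global, probabilistically strong solutions of the Wick ordered
defocusing cubic Schr\"odinger equation on the circle in the critical case of
an additive space-time white noise, with zero or white noise initial data.
Solutions driven by regularizations of one and the same noise converge almost
surely, locally uniformly in time and at a polynomial rate. The limit has the
flow property, depends H\"older continuously on the data in probability, and is a
white noise at each time. The main tool is a Lyapunov functional for the
linearized equation, built from the Lax operator, which remains effective although
the noise destroys every conservation law.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stochastic nonlinear Schr\"odinger equation}

This paper is concerned with the Wick ordered cubic stochastic nonlinear
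Schr\"odinger equation (SNLS) on $\T=\R/\Z$:
\begin{equation}\label{SNLS}
i\dt u-\dx^2u+\N(u)=\phi\xi,\qquad \N(u)=\Big(|u|^2-2\int_\T|u|^2dx\Big)u .
\end{equation}
The sign is the defocusing one. The space-time white noise is $\xi=\dt W$, where
$W=\sum_\ell\beta_\ell e_\ell$, the $\beta_\ell$ are independent real Brownian
motions, and $\{e_\ell\}$ is an orthonormal basis of $L^2(\T;\C)$ as a real Hilbert
space. For $a\ge0$, let $\mu_a$ be the law of $W(a)$, that is, the spatial white
noise of variance $a$. In particular $\mu_0=\dl_0$. Our aim is to solve
\eqref{SNLS} with $\phi=\mathrm{Id}$.

If $\phi$ is Hilbert--Schmidt on $L^2(\T)$, Bourgain's theory \cite{BO93} gives global
well-posedness in $L^2(\T)$; see Cheung and Mosincat \cite{CM}. Below $L^2(\T)$ the
renormalization cannot be avoided \cite{GO}. The renormalized equation without noise
has been solved for Gaussian data smoother than white noise \cite{CO}, and in the
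Fourier--Lebesgue spaces $\mathcal FL^p(\T)$, $p<\infty$ \cite{GH,OW}.
Forlano, Oh, and Wang \cite{FOW} used Fourier--Lebesgue spaces to prove local
well-posedness of \eqref{SNLS} for $\phi=\langle\dx\rangle^{-\alpha}$ and every
$\alpha>0$. They showed that the case $\phi=\mathrm{Id}$, which is the one arising in
fiber optics, is critical, in the same sense as the stochastic quantization equation
in four dimensions, and they left it open. It is also critical for the
probabilistic scaling of Deng, Nahmod, and Yue \cite{DNY}. Oh, Quastel, and Sosoe
solved the corresponding problem for KdV globally in time, and conjectured that SNLS
with $\phi=\mathrm{Id}$ carries $\mu_1$ to $\mu_{1+t}$ \cite[Conjecture~1]{OQS}.

For the equation without forcing, invariance of white noise was conjectured in
\cite{OQV} and proved for fourth order dispersion in \cite{OTW}. A recent preprint
of Deya \cite{Deya} treats \eqref{SNLS} with $\phi=0$ and white noise data. It obtains
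convergence of the Galerkin approximations, without a rate, by constructing
coordinates in which the flow is a rotation. That argument rests on the conservation
of the spectrum of the Lax operator, which fails once a forcing is present.

For real $N\ge1$, set
\[\phi_N=(1-N^{-2}\dx^2)^{-\frac12}.\]
Given $u_0\in H^{-1}(\T)$, let $u_N=u_N[u_0]\in C(\R_+;L^2(\T))$ be the solution of
\eqref{SNLS} with $\phi=\phi_N$ and $u_N(0)=\phi_Nu_0$. The nonlinearity is not
truncated. We write $C_TH^s=C([0,T];H^s(\T))$.

\begin{theorem}\label{THM:1}
Let $a\ge0$ and $-1\le s<-\frac12$, and let $u_0$ have law $\mu_a$ and be independent of
$W$. There is a process $u=u[u_0]\in C(\R_+;H^s(\T))$, adapted to the completed
filtration generated by $u_0$ and $W$, with the following properties. Here $T>0$ is
arbitrary, and $C,\gamma>0$ depend only on $a$, $s$, and $T$.

\smallskip\noindent
\textup{(i) (Convergence).} For all $N\ge1$,
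\[\E\big[1\wedge\|u_N-u\|_{C_TH^s}\big]\le CN^{-\gamma}.\]
In particular, $u_{2^n}\to u$ in $C(\R_+;H^s(\T))$ almost surely.

\smallskip\noindent
\textup{(ii) (Dependence on the data).} If $u_0'$ also has law $\mu_a$ and $(u_0,u_0')$ is
independent of $W$, then
\[\E\big[1\wedge\|u[u_0]-u[u_0']\|_{C_TH^s}\big]
\le C\,\E\big[1\wedge\|u_0-u_0'\|_{H^s}\big]^\gamma.\]

\noindent
\textup{(iii) (Law and flow property).} For every $t\ge0$, the law of $u(t)$ is
$\mu_{a+t}$, and $u(t+\cdot)$ is almost surely the solution with data $u(t)$ driven by
$W(t+\cdot)-W(t)$.
\end{theorem}

By (i), $\N(u_N)$ converges as a space-time distribution. With this limit as the
nonlinearity, $u$ satisfies \eqref{SNLS} with $\phi=\mathrm{Id}$. The solution is
strong in the probabilistic sense: it is a function of the given data and the given
noise. Theorem~\ref{THM:1} thus provides the dynamics asked for in
\cite[Remark~1.2\,(iv)]{FOW}, globally in time, and (iii) gives the conjecture of
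\cite{OQS} for this dynamics.

\begin{remark}
(i) The case $a=0$ is the Cauchy problem with $u_0=0$. If $a>0$, the Cameron--Martin
theorem extends part (i) to the data $v_0+u_0$, for every deterministic $v_0\in L^2(\T)$.

\noindent
(ii) The solution is defined as the limit of the whole family $u_N$. We do not prove
uniqueness in a class of distributional solutions, and we do not treat other
mollifiers or arbitrary deterministic data. These restrictions on $\phi_N$ and $u_0$
come from the a priori bounds of Section~\ref{SEC:reg}. The defocusing sign is
used throughout, since it makes the Lax operator self-adjoint.
\end{remark}

\subsection{On the criticality of the problem and the method of proof}

At the critical regularity one cannot expect the nonlinear part of the solution to be
smoother than the linear part, and we do not use any expansion of the solution.
Instead, we differentiate $u_N$ with respect to $\log N$. The derivative $w$ solves the
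linearized equation with a forcing at frequencies $\sim N$, whose effect on low
frequencies should be a negative power of $N$. This gain survives for a time
independent of $N$ if the exponential growth rate of the linearized flow is
$O(\log N)$. No higher power of $\log N$ would suffice for this argument, while the $L^2$
theory only gives a power of $N$. The proof has three parts.

First, we introduce a norm $\cZ$ that scales like $L^2$ but satisfies
$\|u_N\|_\cZ^2\les\log N$ with high probability. To prove this bound we compare the
law of $u_N(t)$ with invariant measures of the type used by Oh, Quastel, and Valk\'o
\cite{OQV} to approximate white noise.

Second, we show that the growth rate is $O(1+\|u\|_\cZ^2)$, even in the presence of noise
(Proposition~\ref{PROP:E}). If $\ld_j,\psi_j$ are the eigenvalues and eigenfunctions of
the Lax operator $L$ and $\dl L$ is its variation along $w$, the main part of our
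Lyapunov functional is
\[\sum_{j,j'}\frac{|\ip{\psi_{j'}}{\dl L\,\psi_j}|^2}{\eta^2+(\ld_j-\ld_{j'})^2}.\]
The leading term of its time derivative cancels. Since $\eta$ is a fixed constant,
the functional is insensitive to the fine structure of the spectrum, and this is why it
tolerates the noise.

Third, we obtain the negative power of $N$ by applying the resolvent of the recursion
operator to $w$.

The Lax pair and the recursion operator are classical \cite{ZS,AKNS}. The use of
diagonal Green's functions and their microscopic conservation laws at low regularity
is due to Killip, Vi\c san, and their collaborators \cite{KV,HKV,KMV}. One correction
term in our functional is an interaction Morawetz functional in the spirit of
\cite{PV,IT}. Playing a logarithmic growth rate against a polynomial gain goes back to
Yudovich \cite{Yu} and, for NLS, to Bourgain \cite{BO00}. The iteration in time is a
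form of Bourgain's invariant measure argument \cite{BO94,OQS}.

Section~\ref{SEC:space} introduces the norm $\cZ$, and Section~\ref{SEC:reg} contains
the probabilistic bounds on $u_N$. The Lax operator is studied in
Section~\ref{SEC:Lax} and the linearized equation in Section~\ref{SEC:lin}.
Theorem~\ref{THM:1} is proved in Section~\ref{SEC:THM}.

\section{Function spaces and their properties}\label{SEC:space}

We write $\|\cdot\|$ for the $L^2(\T)$-norm of a scalar, vector, or matrix function.
The projection onto functions of mean zero is $\mathbf P_{\ne0}$, and $\dx^{-1}f$ is the
primitive of $\mathbf P_{\ne0}f$ with mean zero. Replacing $u$ by $\cj u/\sqrt2$ and $W$
by $i\cj W$ turns \eqref{SNLS} into
\begin{equation}\label{SNLS2}
du=i\big(\dx^2u-2\N(u)\big)dt+\phi\,dW,
\end{equation}
up to a factor $2^{-1/2}$ in front of the noise. This factor affects only constants,
and we drop it.

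We recall the $L^2$ theory \cite{BO93,CM}. Bourgain's $L^4$-estimate gives
$\|\N(u)\|_{X^{s,-3/8}}\les\|u\|_{X^{0,3/8}}^2\|u\|_{X^{s,3/8}}$ for $s\ge0$; the
term containing the mass obeys the same bound as $|u|^2u$. With It\^o's formula for
the mass, this yields a unique global solution in $C(\R_+;H^s)$ when the data lie in
$H^s$ and $\phi\in\HS(L^2;H^s)$. The solution is locally given by a contraction. Hence, as
long as its $L^2$-norm stays bounded, it depends smoothly on the data and on the
stochastic convolution in $X^{0,3/8}\cap C_tL^2$, and it is the limit of its Galerkin
approximations. On a time interval of length $\tau\le 1$, the nonlinear Duhamel term is
$O(\tau^{1/16}\|u\|^3_{X^{s,3/8}})$ in $X^{s,3/8}\cap C_tH^s$.

For $b\in\R$ and $K\ge1$, define
\[\|f\|_{b,K}^2=\sum_{n\in\Z}\big(K+|2\pi n-b|\big)|\ft f(n)|^2,\]
and let $\|\cdot\|_{b,K,*}$ be the norm with the reciprocal weight. For an interval
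$J\subset\R$, put
\[\|f\|_J^2=\int_J|f|^2dx+|J|\iint_{J\times J}\frac{|f(x)-f(y)|^2}{|x-y|^2}dxdy .\]
Our basic norm is
\begin{equation}\label{Z}
\|u\|_\cZ=\sup_{|J|\le1}\ \sup_{n\in\Z}\ \sup_{\|f\|_J\le1}
\Big|\int_Ju(x)e^{2\pi inx}f(x)dx\Big| .
\end{equation}
It is invariant under translation, modulation, and conjugation, and
$\|u\|_{H^{-1/2}}\les\|u\|_\cZ\le\|u\|$.

\begin{lemma}\label{LEM:form}
For all $b,b'\in\R$, $K\ge1$, and intervals $I$ with $|I|\le1$,
\[\Big|\int_Iufg\,dx\Big|\les K^{-\frac12}\|u\|_\cZ\|f\|_{b,K}\|g\|_{b',K}.\]
\end{lemma}

\begin{proof}
We may assume that $I\subset[0,1]$, $b=b'=0$, and $f,g$ are smooth. Fix a dyadic number
$d_0\sim K^{-1}$ with $d_0\le1$. Let $E_i$ denote averaging over the dyadic intervals of
length $d_i=2^{-i}d_0$, and put $E_{-1}=0$ and $f_i=(E_i-E_{i-1})f$. Then
\[fg=\sum_{i\ge0}\big[(f-E_{i-1}f)g_i+(g-E_ig)f_i\big].\]
By the Poincar\'e inequality on each dyadic interval,
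\[\|f_i\|^2+\sum_{|J|=d_i}\big(\|f-E_{i-1}f\|_J^2+\|f-E_if\|_J^2\big)\les d_i\|f\|_{0,K}^2,\]
and the same holds for $g$. The functions $f_i,g_i$ are constant on each $J$ in this
sum, and $|\int_{J\cap I}uh|\le\|u\|_\cZ\|h\|_J$. By Cauchy--Schwarz in $J$, the $i$th term
contributes $O(d_i^{1/2}\|u\|_\cZ\|f\|_{0,K}\|g\|_{0,K})$. Now sum in $i$.
\end{proof}

\section{On the regularized solutions}\label{SEC:reg}

Fix $S\ge1$ and assume $a+T\le S$. Constants in this section and in
Section~\ref{SEC:THM} may depend on $S$. We write $\partial_\ell$ for the derivative with
respect to $u$ in the direction $\phi e_\ell$, and $\Delta=\sum_\ell\partial_\ell^2$.

\begin{lemma}\label{LEM:law}
For $0\le t\le T$, $p<\infty$, and every Borel function $f:H^{-1}(\T)\to[0,1]$,
\[\E f\big(\phi_N^{-1}u_N(t)\big)\le e^{2N^{-1/4}}\int f\,d\mu_{a+t}+C_pN^{-p}.\]
In particular, the law of $\phi_N^{-1}u_N(t)$ is $O(N^{-1/4})$-close to $\mu_{a+t}$ in
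total variation.
\end{lemma}

\begin{proof}
It is enough to treat continuous $f$. By passing to the limit, it is then enough to
prove the bound for $a>0$ and for the Galerkin approximations $u$ of $u_N$, with uniform
constants. On the Galerkin space, let $p_a$ be the Gaussian density with covariance
$a\phi_N^2$, and let $m_a\les aN$ be the mean of $|u(x)|^2$ under $p_a$. Set
\[F_a=\frac1{2aN^2}\int_\T\big(|u|^4-4m_a|u|^2+2m_a^2\big)dx\ge-C,\qquad \nu_a=e^{-F_a}p_a .\]
The density $\nu_a$ is a function of $\int|u|^2$ and $\int(|\dx u|^2+|u|^4)$, so the
Hamiltonian part of the dynamics preserves it. Since $aF_a$ is a Wick polynomial of
degree four, $(\partial_a+\frac12\Delta)(aF_a)=0$ and $(a\Delta-u\cdot\nabla)F_a=-4F_a$.
Together with $\partial_ap_a=\frac12\Delta p_a$, this gives
\[\big(\partial_a-\tfrac12\Delta\big)\nu_a=\cR_a\nu_a,\qquad
\cR_a=-\frac3aF_a-\frac12\sum_\ell(\partial_\ell F_a)^2 .\]
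The fourth power of the covariance kernel has integral $O(a^4N^3)$, so $F_a/a$ is
$O(N^{-1/2})$ in $L^2(p_a)$. Also, $\sum_\ell(\partial_\ell F_a)^2$ has mean
$O(a^{-2}N^{-4}m_a^3)=O(N^{-1})$. By hypercontractivity, $F_a$ and $\cR_a$ are
$O_q(N^{-1/2})$ in $L^q(p_a)$, and hence in $L^q(\nu_a)$, for every $q<\infty$.

For $h\ge0$ we have the Feynman--Kac inequality
\[\E\Big[h(u(t))\exp\Big(-F_a(u(0))+\int_0^t\cR_{a+t'}(u(t'))dt'\Big)\Big]\le\int h\,\nu_{a+t}.\]
Indeed, for the process killed on leaving a ball this is the maximum principle for the
forward equation, and we let the radius tend to infinity. Let $\tau$ be the first time
at which $|F_a(u(0))|+\int_0^t|\cR|dt'\ge N^{-1/4}$. Then
\[\E[h(u(t));\,t<\tau]\le e^{N^{-1/4}}\int h\,\nu_{a+t}.\]
Taking $h=|\cR_{a+t}|^q$ and using Markov's inequality, we get
$P(\tau\le T)\les_qN^{-q/4}$. Finally, $\nu_{a+t}\le e^{N^{-1/4}}p_{a+t}$ outside a set of
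$\nu_{a+t}$-measure $O_q(N^{-q/4})$.
\end{proof}

It is convenient to realize the data as $u_0=W(0)-W(-a)$ for a two-sided Wiener
process, and to set
\begin{equation}\label{neg}
u_N(t)=\phi_N\big(W(t)-W(-a)\big),\qquad-a\le t\le0 .
\end{equation}
Put $\dl=10^{-3}$ and
\[\|u\|_{(N)}=\|u\|_\cZ+N^{-\frac12}\|u\|,\qquad
q_{k,k'}=\sum_{|m|>\sqrt N}\frac{\ft u(m+k)\cj{\ft u(m+k')}}{2\pi m}.\]
Given a constant $A_0\ge1$, we call $u$ \emph{good} if
\begin{equation}\label{good}
\begin{gathered}
\|u\|_{(N)}^2\le A_0\log N,\qquad\|u\|_{L^4}\le N^{\frac12+\dl},\qquad
\|\ft u\|_{\ell^\infty}\le N^\dl,\\
|q_{k,k'}|\le N^{-\frac14+\dl}\quad\text{whenever }\min(|k|,|k'|)\le N^{\frac1{10}} .
\end{gathered}
\end{equation}

\begin{lemma}\label{LEM:good}
There is $A_0=A_0(S)$ such that, for large $N$ and $N\le N'\le eN$, with probability at
least $1-N^{-60}$ the function $u_{N'}(t)$ is good for all $t\in[-a,T]$.
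\end{lemma}

\begin{proof}
We first show that, at a fixed time and outside an event of probability $O(N^{-300})$,
we have $\|u\|_{H^{1/3}}\le N$, and \eqref{good} holds with the right-hand sides halved.
By Lemma~\ref{LEM:law}, we may take $u=\phi_{N'}W(a')$ with $a'\le S$.

The bounds on $\ft u$ and in $L^2$, $L^4$, and $H^{1/3}$ follow from Gaussian moment
estimates. The variance of $q_{k,k'}$ is $O(N^{-1/2})$. Its mean vanishes for $k\ne k'$.
For $k=k'$ the mean is $O(|k|N^{-1/2})$, because the symbol of $\phi_{N'}^2$ is even and has
bounded variation. Hypercontractivity therefore handles $|k|,|k'|\le N^{10}$. For the
remaining indices, $|q_{k,k'}|\les|k-k'|^{-1/3}\|u\|^2_{H^{1/3}}\les N^{-1}$.

Consider now \eqref{Z}. By the $L^4$-bound, shrinking $J$ so that its endpoints lie in
$N^{-3}\Z$ causes an error $O(1)$. For such $J$, the integral is at most
\[C|n|^{-\frac13}\|u\|_{H^{1/3}}\|\ind_Jf\|_{H^{1/3}}\les|n|^{-\frac13}N|J|^{-\frac13},\]
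which is $O(1)$ if $|n|>N^6$. By periodicity, only polynomially many pairs $(J,n)$ remain.
Fix one, and let $u_k$, $k\ge0$, be the coefficients of $ue^{2\pi inx}$ in the orthonormal
cosine basis of $L^2(J)$. The square of the supremum over $f$ is comparable to
$\sum_k(1+k)^{-1}|u_k|^2$. This has mean $O(\log N)$, since $\E|u_k|^2\les1$ and
$\sum_k\E|u_k|^2\les N$. The supremum is a $1$-Lipschitz function of $u\in L^2$, so
Gaussian concentration and a union bound give the claim if $A_0$ is large.

Apply the claim on a grid of times $t_i$ of spacing $N^{-200}$ that contains $0$. The
local theory in $H^{1/4}$, the bound in $H^{1/3}$, and the Gaussian tails of the
stochastic convolution \cite[Section~3]{FOW} give
$\|u(t)-u(t_i)\|_{H^{1/4}}\le N^{-5}$ on $[t_i,t_{i+1}]$, outside an event of probability
$O(N^{-300})$. Such a perturbation preserves \eqref{good}.
\end{proof}

\section{On the Lax operator}\label{SEC:Lax}

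Let $\s=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. To a function $u$ we
associate the Hermitian matrices
$\bu=\left(\begin{smallmatrix}0&u\\\cj u&0\end{smallmatrix}\right)$ and $Q_u=-i\s\bu$, and
likewise for other letters. The off-diagonal part of a matrix $X$ is $X^\od$. Every
off-diagonal matrix is uniquely of the form $\bv=\bv^1+i\bv^2$ with $\bv^1,\bv^2$
Hermitian. We use this to extend real-linear maps complex-linearly.

With $\rho=|u|^2-2\int|u|^2$, the Lax pair is
\begin{align*}
A(z)&=-iz\s+\bu,& V(z)&=-2iz^2\s+2z\bu+i\s(\bu_x-\rho),\\
L&=i\s\dx+Q_u,& P&=i\s(2\dx^2-2\bu\dx-\bu_x-\rho).
\end{align*}
Equation \eqref{SNLS2} with $\phi=0$ is equivalent to $A_t-V_x+[A,V]=0$, and also to
$\dt L=[P,L]$. On $L^2(\T;\C^2)$, the operator $L$ is self-adjoint and $P$ is
skew-symmetric. The linearized equation is $\dt\bw=\cL_u\bw$, where
\[\cL_u\bw=i\s\Big(\bw_{xx}-2\rho\bw-2\Big(\tr(\bu\bw)-2\int_\T\tr(\bu\bw)dx\Big)\bu\Big).\]
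We also set
\[\ta[\bw]=\dx^{-1}\tr(\bu\bw),\qquad\nabla^zX=\dx X-[A(z),X],\qquad G(z)=(L-z)^{-1}.\]
In this section and the next we assume
\begin{equation}\label{small}
\kk\ge10,\qquad\|u\|_\cZ^2<\eps_0\kk,
\end{equation}
where $\eps_0$ is a small absolute constant. All implicit constants are absolute.
In Subsection~\ref{SUB:G} we allow $u\in L^2$; afterwards $u$ and $w$ are smooth.

\subsection{Green's functions}\label{SUB:G}

Let $z=\ld+iK$ with $K\ge\kk$, and put $\eps_K=(\eps_0\kk/K)^{1/2}$. Let $U(x,y)$ be the
transfer matrix of $\psi_x=A(z)\psi$ on $\R$.

\begin{lemma}\label{LEM:dich}
There are complementary periodic projections $\pi_\pm=\frac12(1\mp\s)+O(\eps_K)$ such that
$\nabla^z\pi_\pm=0$ and $|U(x,y)\pi_\pm(y)|\les e^{-K|x-y|/2}$ for $\pm(x-y)\ge0$.
\end{lemma}

\begin{proof}
Let $0\le x-y\le K^{-1}$ and $U_0(x)=\chi(Kx)e^{-izx\s}$, where $\chi\in C_c^\infty((-2,2))$
equals $1$ on $[-1,1]$. If $\mathcal I$ is convolution with $\ind_{x>0}U_0$, then the $n$th
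term of the Dyson series for $U(x,y)$ is
\[\int_y^xU_0(x-x')\bu(x')\big[(\mathcal I\ind_{[y,x]}\bu)^{n-1}U_0(\cdot-y)\big](x')dx' .\]
Measure the two components of a vector in $\|\cdot\|_{-\ld,K}$ and $\|\cdot\|_{\ld,K}$. The
columns of $U_0$ have norm $O(1)$, and $\mathcal I$ is bounded from the dual norm to this
norm. By Lemma~\ref{LEM:form}, the $n$th term is at most $(C\eps_K)^n$. Therefore
$U(x,y)=e^{-iz(x-y)\s}+O(\eps_K)$.

When $x-y=K^{-1}$, the entries of the main term have moduli $e$ and $e^{-1}$. Thus
$U(x,y)$ maps the cone $\{|\psi_2|\le C\eps_K|\psi_1|\}$ into itself, contracts slopes
there, and multiplies $|\psi_1|$ by at least $e^{1/2}$. Its inverse does the same with
the components exchanged. Each cone therefore contains a unique invariant line field,
which is periodic by uniqueness. These two line fields define $\pi_\pm$.
\end{proof}

The kernel of $iG(z)\s=(\dx-A(z))^{-1}$ is the periodization of the kernel equal to
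$\pm U(x,y)\pi_\pm(y)$ for $\pm(x-y)>0$. Using also $G(\cj z)=G(z)^*$, we get
\begin{equation}\label{Gker}
|G(x,y;\ld\pm iK)|\les e^{-K\operatorname{dist}(x,y)/2}.
\end{equation}
Moreover, the diagonal Green's function $g=i(G(x+,x)+G(x-,x))\s$ is equal to
$\alpha(\pi_+-\pi_-)$, where $\alpha=\frac{1+\varrho}{1-\varrho}$ and $\varrho$ is the
Floquet multiplier with $|\varrho|\le e^{-K/2}$. Hence
\begin{equation}\label{g}
\nabla^zg=0,\qquad\tr g=0,\qquad g^2=\alpha^2,\qquad g=-\alpha\s+O(\eps_K),\qquad|\alpha|\sim1 .
\end{equation}

\begin{lemma}\label{LEM:Gamma}
For every traceless $F\in L^1(\T)$ there are a unique periodic traceless $X=\G_zF$ and a
unique $c\in\C$ such that
\begin{equation}\label{Gam}
\nabla^zX=F-ic\s,\qquad\int_\T\tr(\s X)dx=0 .
\end{equation}
We have $|c|\les\|F\|_{L^1}$. The kernels of $\G_z$ and of $\G_z^\od:F\mapsto(\G_zF)^\od$ satisfy
\begin{equation}\label{Gamker}
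|\G_z(x,y)|\les1,\qquad\int_\T|\G_z^\od(x,y)|^2dx\les\frac\kk K .
\end{equation}
For traceless $Y$, we have $\G_z\nabla^zY=Y-\omega(Y)g$, where $|\omega(Y)|\les\|Y\|_{L^1}$.
\end{lemma}

\begin{proof}
Write $X=\pi_+X\pi_-+\pi_-X\pi_++\chi g$ with $\chi$ scalar. The operator $\nabla^z$
preserves this splitting. The last component of \eqref{Gam} reads
$2\alpha^2\chi'=\tr(g(F-ic\s))$. Since $|\int\tr(g\s)|\sim1$, this determines $c$, and it
determines $\chi$ up to a constant. By Lemma~\ref{LEM:dich}, the first two components are
uniquely obtained by integrating $F-ic\s$ against kernels of size
$e^{-K\operatorname{dist}(x,y)}$. The normalization in \eqref{Gam} then fixes the constant.
The bounds follow, using $g^\od=O(\eps_K)$. The last assertion follows from uniqueness,
with $\omega(Y)=\int\tr(\s Y)/\int\tr(\s g)$.
\end{proof}

As the solution operator of an invertible linear problem, $\G_z$ is analytic in $z$ and
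in $u\in L^2$. Its derivative in a direction $e$ is $F\mapsto\G_z[\be,\G_zF]$.

\subsection{The recursion operator}

Write
\[X_z=\G_z\bw=i(\bv_z+\ta_z)\s,\]
with $\bv_z$ off-diagonal and $\ta_z$ scalar. Then \eqref{Gam} says that
$c=\int\tr(\bu\bv_z)$, $\ta_z=\ta[\bv_z]$, and
\begin{equation}\label{R}
\bw=(2z-R)\bv_z,\qquad R\bv=i\s\big(\bv_x-2\ta[\bv]\bu\big).
\end{equation}
The matrix $\cJ_z=i\s[\bu,\bv_z]$ is a multiple of the identity, and we regard it as a scalar.

\begin{lemma}\label{LEM:rec}
Let $u$ solve \eqref{SNLS2} with $\phi=0$, and let $\dt\bw=\cL_u\bw$. Then
\begin{equation}\label{cons}
\dt\bv_z=\cL_u\bv_z,\qquad\dt\ta_z=\dx\big(4z\ta_z-2\ta[\bw]+\cJ_z\big).
\end{equation}
\end{lemma}

\begin{proof}
The operator $\widetilde\nabla=\dt-[V,\cdot\,]$ commutes with $\nabla^z$. Let $\dl V$ be the
variation of $V$ along $w$. Differentiating $A_t-V_x+[A,V]=0$ along $w$ and in $z$ gives
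$\widetilde\nabla\bw=\nabla^z\dl V$ and $\widetilde\nabla(-i\s)=\nabla^z\partial_zV$. Hence
$Y=\widetilde\nabla X_z-\dl V-c\,\partial_zV$ satisfies $\nabla^zY=-i\dot c\s$. With $\bv=\bv_z$,
we have
\begin{align*}
[V,X_z]&=2iz\s\tr(\bu\bv)-[\bu_x,\bv]-(4z^2+2\rho)\bv-4iz\ta_z\s\bu+2\ta_z\bu_x,\\
\dl V&=(2z+i\s\dx)\bw-i\s\Big(\tr(\bu\bw)-2\int\tr(\bu\bw)\Big).
\end{align*}
Inserting \eqref{R} and its consequence $\tr(\bu\bw)=2z\tr(\bu\bv)+i\s[\bu,\bv_x]$, we find
\[Y=i\s\Big(\dt\ta_z-\dx\big(4z\ta_z-2\ta[\bw]+\cJ_z\big)\Big)-i\s(\dt\bv-\cL_u\bv).\]
Thus $\int\tr(\s Y)=0$, and the uniqueness in Lemma~\ref{LEM:Gamma} gives $Y=0$.
\end{proof}

\subsection{Square function estimates}

From now on $\z=\ld+i\kk$. For a matrix function $X$, and for a family
$X=(X_\ld)_{\ld\in\R}$ of matrix functions in $H^1$, set respectively
\begin{align*}
\|X\|_{\cH_\ld}^2&=\|X_{11}\|_{0,\kk}^2+\|X_{22}\|_{0,\kk}^2
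+\|X_{12}\|_{-2\ld,\kk}^2+\|X_{21}\|_{2\ld,\kk}^2,\\
\tn X^2&=\int_\R\big(\|X_\ld\|^2+\kk^{-2}\|\nabla^\ld X_\ld\|^2\big)d\ld .
\end{align*}

\begin{lemma}\label{LEM:prof}
We have
\[\int_\R\|X_\ld\|_{\cH_\ld}^2d\ld+\sup_{\Ld>0}\Big\|\int_{-\Ld}^\Ld X_\ld^\od d\ld\Big\|^2\les\kk\tn X^2.\]
\end{lemma}

\begin{proof}
We have $(\dx+i\ld[\s,\cdot\,]+\kk)X_\ld=\kk X_\ld+\nabla^\ld X_\ld+[\bu,X_\ld]$. The inverse of
the operator on the left is bounded from the dual of $\cH_\ld$ to $\cH_\ld$. By
Lemma~\ref{LEM:form},
\[\|X_\ld\|_{\cH_\ld}\les\kk^{\frac12}\|X_\ld\|+\kk^{-\frac12}\|\nabla^\ld X_\ld\|
+\eps_0^{\frac12}\|X_\ld\|_{\cH_\ld},\]
which gives the first bound.

For the second, we may assume $X_\ld=0$ for $|\ld|>\Ld$. Put $f=X_{12}$, $h=X_{22}-X_{11}$,
and $F=(\nabla^\ld X)_{12}$. Let $\check f(y)=\int e^{2i\ld y}f_\ld d\ld$, and define
$\check h$ and $\check F$ in the same way. Then $(\dx+\partial_y)\check f=\check F+u\check h$, so
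\[\|\check f(0)\|^2=-2\Re\int_0^\infty\ip{\check f}{\check F+u\check h}dy
=-2\pi\Re\int_\R\ip{f_\ld}{(\mathbb PF)_\ld+u(\mathbb Ph)_\ld}d\ld,\]
where $\mathbb P$ is a Riesz projection in $\ld$. This projection is bounded on $L^2_\ld$
with values in any fixed Hilbert space. By Lemma~\ref{LEM:form} and the first bound, the
right-hand side is $O(\kk\tn X^2)$. The entry $X_{21}$ is treated in the same way.
\end{proof}

Let $\{\psi_j\}$ be an orthonormal basis with $L\psi_j=\ld_j\psi_j$. On the space $\HS$ of
Hilbert--Schmidt operators, $\cD=[L,\cdot\,]$ is self-adjoint, and
\[(f(\cD)Z)\psi_j=f(L-\ld_j)Z\psi_j,\qquad\ip Z{Z'}=\sum_j\ip{Z\psi_j}{Z'\psi_j}.\]
We use these formulas as definitions for operators outside $\HS$. We call $Z$
\emph{finite} if the $Z\psi_j$ lie in $H^1$ and all but finitely many of them vanish. The
restriction of the kernel of a trace class operator $Z$ to $x=y$ is $\diag Z$. Set
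\[\|Z\|_1=\|Z\|_\HS+\kk^{-1}\|\cD Z\|_\HS,\qquad
\Pi_\ld=\frac{G(\z)-G(\cj\z)}{2\pi i}=\frac\kk\pi G(\z)G(\cj\z).\]
Note that $\int\Pi_\ld d\ld=1$.

\begin{lemma}\label{LEM:diag}
The operators $\cK_x^\pm:f\mapsto\big((G(\ld\pm i\kk)f)(x)\big)_{\ld\in\R}$ are bounded from
$L^2(\T)$ to $L^2(\R)$, uniformly in $x$. Consequently, for $G=G(\ld\pm i\kk)$,
\begin{equation}\label{sq}
\int_\R\big(\|\diag(GZ)\|^2+\|\diag(ZG)\|^2\big)d\ld\les\|Z\|_\HS^2 .
\end{equation}
If $Z$ is finite, then
\begin{equation}\label{trace}
\int_\R\|\diag(Z\Pi_\ld)\|_{\cH_\ld}^2d\ld\les\kk\|Z\|_1^2,\qquad
|\ip Z\bw|\les\kk^{\frac12}\|w\|\,\|Z\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Gker}, $\tr\Pi_\ld(x,x)\les1$. Hence $|(\Pi_\ld f)(x)|^2\les\ip f{\Pi_\ld f}$, and
the right-hand side has integral $\|f\|^2$. The functions $\cK_x^\pm f$ belong to opposite
Hardy spaces, and their difference is $2\pi i(\Pi_\ld f)(x)$. This proves the first claim.
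Applying it to the columns $Z(\cdot,x)$ and $Z^*(\cdot,x)$ gives \eqref{sq}.

Next, $(Z\psi_j)_x=A(\ld_j)Z\psi_j-i\s(\cD Z)\psi_j$ and $(\psi_j^*\s)_x=-\psi_j^*\s A(\ld_j)$.
Therefore $X_\ld=\diag(Z\Pi_\ld)\s$ satisfies
\[\nabla^\ld X_\ld=-i\big[\s,\diag\big(Z(L-\ld)\Pi_\ld\big)\s\big]-i\s\diag\big((\cD Z)\Pi_\ld\big)\s .\]
Since $(L-\ld)\Pi_\ld=\frac\kk{2\pi}(G(\z)+G(\cj\z))$, \eqref{sq} gives $\tn X\les\|Z\|_1$. Now
\eqref{trace} follows from Lemma~\ref{LEM:prof} and $\int X_\ld d\ld=(\diag Z)\s$.
\end{proof}

For $0<\eta\le1$, define
\[\cG=(\cD-i\eta)^{-1},\qquad\sT=\sT[w]=\cG Q_w .\]

\begin{lemma}\label{LEM:T}
Uniformly in $0<\eta\le1$ and $K\ge\kk$,
\begin{gather}
\|(\cD-iK)^{-1}Q_w\|_\HS^2\les K^{-1}\|w\|^2,\qquad\|\sT\|_\HS^2\les\eta^{-2}\kk\|w\|^2,\label{T1}\\
\int_\R\|X_\z\|^2d\ld\les\|\sT\|_\HS^2,\label{T2}\\
\|w\|^2+\int_\R\big(\|\ta_\z\|_{0,\kk}^2+\|\cJ_\z\|_{0,\kk,*}^2\big)d\ld\les\kk\|\sT\|_\HS^2 .\label{T3}
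\end{gather}
Moreover,
\begin{equation}\label{T4}
\int_\R\Im\ta_\z\,d\ld=-\frac\pi2\ta[\bw].
\end{equation}
\end{lemma}

\begin{proof}
Assumption \eqref{small} remains true with $K$ in place of $\kk$. The first bound in
\eqref{T1} is then the dual of the second bound in \eqref{trace}, applied to $-iw$. The
second bound in \eqref{T1} follows from the case $K=\kk$.

To prove \eqref{T2}, let $g=g(\z)$ and $G=G(\z)$, and let $\dl g$ be the variation of $g$
along $w$. Then $\nabla^\z\dl g=[\bw,g]$. Since $Q_w=[L,\sT]-i\eta\sT$,
\[\dl g=-2i\diag(GQ_wG)\s=-2i\diag(\sT G-G\sT-i\eta G\sT G)\s .\]
By \eqref{sq}, the first two terms are $O(\|\sT\|_\HS)$ in $L^2_{\ld,x}$. So is the third,
by \eqref{Gker} and $\int\|\sT G\|_\HS^2d\ld=\pi\kk^{-1}\|\sT\|_\HS^2$. For a smooth scalar
function $f$, computing the trace in the basis $\{\psi_j\}$ gives
\begin{align*}
\frac12\int f\tr\big(\bw(g-g(i\Ld))\big)dx&=-\Tr\big(fQ_w(G-G(i\Ld))\big)\\
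&=i\Tr\big((\s f'+\eta f)\sT(G-G(i\Ld))\big).
\end{align*}
As $\Ld\to\infty$, both $g(i\Ld)^\od$ and $\|G(i\Ld)\|_\HS$ tend to zero. By \eqref{sq}, it
follows that $\tr(\bw g)=\dx\chi_1+\chi_2$, where $\chi_1,\chi_2$ are $O(\|\sT\|_\HS)$ in
$L^2_{\ld,x}$. From $2\bw g=[\bw,g]+\tr(\bw g)$ and \eqref{g}, we obtain
\[2\alpha^2\bw=\nabla^\z\big((\dl g+\chi_1)g\big)+\chi_2g .\]
Take traceless parts and apply Lemma~\ref{LEM:Gamma}. This proves \eqref{T2}. It also
shows that the constant $c=c_\z$ in \eqref{Gam}, for $F=\bw$, satisfies
$\int|c_\z|^2d\ld\les\|\sT\|_\HS^2$.

Now write $\bv_\z=\bv^1+i\bv^2$ with Hermitian parts, and correspondingly
$X_\z=X^1+iX^2$, where $X^k=i(\bv^k+\ta[\bv^k])\s$. The matrices $X^k$, $A(\ld)$, $\bw$, and
$i\s$ lie in the real Lie algebra $\mathfrak{su}(1,1)$. We have
$\nabla^\ld X_\z=\bw-ic_\z\s+\kk[\s,X_\z]$, and $\bw$ does not contribute to the equation for
$X^2$. Hence $\tn{X^2}\les\|\sT\|_\HS$.

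Since $u$ and $w$ are smooth, iterating \eqref{R} and using \eqref{Gamker} gives
$\bv_z=\frac{\bw}{2z}+O_{u,w}(|z|^{-2})$ in $L^2$ for $\Im z\ge\kk$. Therefore
$\int\bv^2d\ld=-\frac\pi2\bw$ by contour integration. This implies \eqref{T4} and, by
Lemma~\ref{LEM:prof}, the bound on $w$ in \eqref{T3}. Lemmas~\ref{LEM:prof} and
\ref{LEM:form} give the remaining bounds in \eqref{T3} for $\Im\ta_\z=\ta[\bv^2]$ and
$\Im\cJ_\z=i\s[\bu,\bv^2]$. Finally, $\ta_z$ and $\cJ_z$ belong to the Hardy space of
$\{\Im z>\kk\}$, so their real parts are the Hilbert transforms in $\ld$ of their
imaginary parts.
\end{proof}

\section{Linearized estimates}\label{SEC:lin}

In this section $\phi$ is a real even Fourier multiplier with rapidly decaying symbol. We
assume that the convolution kernel $\cC$ of $\phi^2$ satisfies
\begin{equation}\label{C}
\cC\ge0,\qquad\int_\T\cC\,dx=1,\qquad\cC(0)\le e^\kk .
\end{equation}

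\begin{proposition}\label{PROP:E}
There is a real quadratic form $\cE_u$ on $L^2(\T)$, depending smoothly on $u\in H^1(\T)$
subject to \eqref{small}, such that
\begin{equation}\label{E1}
\kk^{-1}\|w\|^2\les\cE_u(w)\les\kk\|w\|^2
\end{equation}
and the following holds. Let $u$ and $w$ be adapted and smooth in $x$, let $u$ solve
\eqref{SNLS2}, and let
\[dw=(\cL_uw+f)dt+\sum_\ell F_\ell\,d\beta_\ell .\]
As long as \eqref{small} holds, the drift of $\cE_u(w)$ is at most
\begin{equation}\label{E2}
C\kk\,\cE_u(w)-C^{-1}\|\ta[\bw]\|^2+C\kk^3\Big(\|f\|^2+\sum_\ell\|F_\ell\|^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: The functional.} Put $\ta=\ta[\bw]$, $h(x)=\eta^2/(\eta^2+x^2)$, and
\[\varphi_\z=-\dx^{-1}\ta_\z,\qquad\Theta=\int_\R\varphi_\z\Pi_\ld\,d\ld,\qquad
\mathcal M=\int_\R\int_\T\Im\ta_\z\cdot\dx^{-1}\Re\ta_\z\,dxd\ld .\]
Since $\cD\Theta=-i\s\int\ta_\z\Pi_\ld d\ld$, the dual of \eqref{sq} and \eqref{T2} give
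\begin{equation}\label{Th}
\|\Theta\|_\HS^2+\|\cD\Theta\|_\HS^2+|\mathcal M|\les\|\sT\|_\HS^2
\end{equation}
uniformly in $\eta$. Define
\[\cE^0=\|\sT\|_\HS^2+2\Re\ip{h(\cD)Q_w}\Theta-\ip{\cD^2h(\cD)\Theta}\Theta,
\qquad\cE=\cE^0-\eta\mathcal M .\]
We have $h(\cD)Q_w=\eta^2\cG^*\sT$ and $0\le\cD^2h(\cD)\le\eta^2$. Hence
$\cE=(1+O(\eta))\|\sT\|_\HS^2$. We now fix $\eta$ to be a small absolute constant. Then
\eqref{E1} follows from Lemma~\ref{LEM:T}, and by density it extends to $u\in H^1$ and
$w\in L^2$. Smooth dependence on $u$ follows from the resolvent identities for $\cG$, $G$,
and $\G_\z$.

\medskip\noindent
\textbf{Step 2: The Hamiltonian part.} Suppose that $\phi$, $f$, and $F_\ell$ vanish. We claim
that
\begin{equation}\label{E3}
\dt\cE\le C\kk\|\sT\|_\HS^2-\pi\eta\|\ta\|^2 .
\end{equation}
As operators, $[L,\bw]=i\s(\dx\bw+\bw\dx-\tr(\bu\bw))$ and $[L,\ta]=i\s\ta_x$. It follows that
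the variation of $P$ along $w$ is $[B,L]$, where $B=\bw+2\ta$. Here the Wick ordering
supplies exactly the constant that makes $\ta$ periodic. Varying the Lax equation, we get
\begin{equation}\label{E4}
\dt Q_w-[P,Q_w]=\cD^2B .
\end{equation}
For scalar $\varphi$ we have $[P,\varphi]=4\varphi_xL-2\varphi_xQ_u+2i\s\varphi_{xx}$. Also,
$\dt\Pi_\ld=[P,\Pi_\ld]$. Therefore \eqref{cons} gives
\begin{equation}\label{E5}
\dt\Theta-[P,\Theta]=2\ta+E
\end{equation}
on each eigenfunction, where
\[E=\int_\R\Big(\frac{4\kk}\pi\ta_\z G(\cj\z)
+\big(2i\s(\dx\ta_\z)-2\ta_\z Q_u-\mathbf P_{\ne0}\cJ_\z\big)\Pi_\ld\Big)d\ld .\]
For finite $Z$,
\begin{equation}\label{E6}
|\ip Z{E-\bw}|\les\kk\|\sT\|_\HS\|Z\|_1 .
\end{equation}
Indeed, the first term of $E$ is handled by \eqref{sq} and \eqref{T2}. The coefficient of
$\Pi_\ld$ has norm $O(\|\ta_\z\|_{0,\kk}+\|\cJ_\z\|_{0,\kk,*})$ in the dual of $\cH_\ld$, by
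Lemma~\ref{LEM:form}. So this term and the term $\bw$ are handled by \eqref{trace} and
\eqref{T3}.

Transport the eigenfunctions by $\dt\psi_j=V(\ld_j)\psi_j=P\psi_j$. They remain an
orthonormal eigenbasis with the same eigenvalues, and $\dt-P$ commutes with $L$ and its
resolvents. With $L_j=L-\ld_j$, $a_j=Q_w\psi_j$, and $b_j=\Theta\psi_j$, we have
$\cE^0=\sum_j\cE_j$, where
\[\cE_j=\ip{a_j}{(\eta^2+L_j^2)^{-1}a_j}+2\Re\ip{h(L_j)a_j}{b_j}-\ip{L_j^2h(L_j)b_j}{b_j}.\]
Let $Y=h(\cD)(Q_w-\cD^2\Theta)$. By \eqref{Th}, $\|Y\|_1\les\|\sT\|_\HS$. From \eqref{E4} and
\eqref{E5},
\begin{align*}
\tfrac12\dt\cE_j&=\Re\ip{(1-h(L_j))a_j+L_j^2h(L_j)b_j}{B\psi_j}+\Re\ip{Y\psi_j}{(2\ta+E)\psi_j}\\
&=\Re\ip{Q_w\psi_j}{B\psi_j}+\Re\ip{Y\psi_j}{(E-\bw)\psi_j}.
\end{align*}
The key cancellation is that the Hermitian matrices $Q_w$ and $\bw$ anticommute. The first
term on the last line therefore equals $2\ip{\psi_j}{\ta Q_w\psi_j}$.

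Integrate in time, multiply by $\Ld^2/(\Ld^2+\ld_j^2)$, and sum in $j$. By \eqref{E6}, the
partial sums of the second term are $O(\kk\|\sT\|_\HS^2)$, uniformly in $\Ld$. The first
term sums to $2\Ld^2\Tr(\ta Q_w(\Ld^2+L^2)^{-1})$. Since $L^2=-\dx^2+\bu_x+|u|^2$, replacing
$L^2$ by $-\dx^2$ changes this by $O_{u,w}(\Ld^{-1})$. After the replacement the trace
vanishes, because $\ta Q_w$ is off-diagonal. Letting $\Ld\to\infty$, we obtain
$|\dt\cE^0|\les\kk\|\sT\|_\HS^2$.

Next, \eqref{cons} and an integration by parts give
\[\dt\mathcal M=\int_\R\int_\T\Big(-2\ta\Im\ta_\z-4\kk|\ta_\z|^2+\Im\big(\ta_\z\cj{\cJ_\z}\big)\Big)dxd\ld .\]
By \eqref{T2}--\eqref{T4}, this equals $\pi\|\ta\|^2+O(\kk\|\sT\|_\HS^2)$, which proves \eqref{E3}.

\medskip\noindent
\textbf{Step 3: Derivatives in the directions of the noise.} Let $\be_\ell$ be the matrix
associated with $\phi e_\ell$, and let $\cQ_\ell=[Q_{\phi e_\ell},\cdot\,]$, which is
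self-adjoint on $\HS$. We use Bessel's inequality in the form
\begin{equation}\label{Bes}
\sum_\ell\Big|\int_\T\phi e_\ell(y)H(y)dy\Big|^2\les\int_\T|H(y)|^2dy,
\end{equation}
where $H$ takes values in a Hilbert space. Call a $u$-dependent operator $\cA$ between
Hilbert spaces \emph{tame} if it has norm $O(1)$ and the operators
\[\sum_\ell(\partial_\ell\cA)^*\partial_\ell\cA,\qquad
\sum_\ell\partial_\ell\cA(\partial_\ell\cA)^*,\qquad\Delta\cA\]
have norm $O(\kk)$. Sums and adjoints of tame operators are tame. So are products, by the
Leibniz rule and Cauchy--Schwarz.

For $K\in\{\kk,2\kk,4\kk,\dots\}$, let $\ind_K$ be the spectral projection onto
$\{K/2<|\cD|\le K\}$, or onto $\{|\cD|\le\kk\}$ if $K=\kk$. Then
\begin{equation}\label{N1}
\sum_\ell\|\ind_K\cQ_\ell Z\|_\HS^2\les\min(K,e^\kk)\|Z\|_\HS^2 .
\end{equation}
The bound by $e^\kk$ holds because $\sum_\ell|\phi e_\ell(x)|^2=2\cC(0)$. For the bound by $K$,
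\eqref{Bes} and \eqref{Gker} give
$\sum_\ell\|G(\ld_j+iK)Q_{\phi e_\ell}Z\psi_j\|^2\les K^{-1}\|Z\psi_j\|^2$. This controls
$Q_{\phi e_\ell}Z$, and taking adjoints controls $ZQ_{\phi e_\ell}$.

The norm of $\cG\ind_K$ is $O(1)$ for $K=\kk$ and $O(K^{-1})$ otherwise. Summing \eqref{N1} in
$K$, we find
\[\sum_\ell\|\cG\cQ_\ell Z\|_\HS^2\les\kk\|Z\|_\HS^2,\qquad
\Big\|\sum_\ell\cQ_\ell\cG\cQ_\ell Z\Big\|_\HS\les\kk\|Z\|_\HS,\]
and the same holds with $\cG^*$. Since $\partial_\ell\cG=-\cG\cQ_\ell\cG$, the operator $\cG$ is tame.

The derivative of $\cK_x^\pm$ in a direction $e$ is
$-\int G(x,y;\ld\pm i\kk)Q_e(y)\cK_y^\pm dy$, where the kernel acts by multiplication on
$L^2_\ld$. The second derivative is the corresponding double integral. By \eqref{Gker},
Lemma~\ref{LEM:diag}, \eqref{Bes}, and \eqref{C}, the operators $\cK_x^\pm$ are tame uniformly
in $x$. Hence so is the map $Z\mapsto(\tr\diag(Z\Pi_\ld))_\ld$ from $\HS$ to $L^2_{\ld,x}$, and so is
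its adjoint $\varphi\mapsto\Theta$.

Let $\bZ[w]=(\sT[w],(X_\z)_\ld)\in\HS\oplus L^2_{\ld,x}$, and denote the norm of this space by
$|\cdot|$. We have shown that $\cE=\Re\ip\bZ{\cA\bZ}$ with $\cA$ real-linear, symmetric, and
tame, and that $|\bZ|^2\sim\cE$. Moreover, $\partial_\ell\sT=-\cG\cQ_\ell\sT$ and
$\partial_\ell X_\z=\G_\z[\be_\ell,X_\z]$. By \eqref{Gamker}, \eqref{Bes}, and \eqref{C},
\begin{equation}\label{N2}
\sum_\ell\|\G_z[\be_\ell,X]\|^2+\Big\|\sum_\ell\big[\be_\ell,\G_z[\be_\ell,X]\big]\Big\|^2\les\|X\|^2
\qquad(\Im z\ge\kk).
\end{equation}
Consequently,
\begin{equation}\label{N3}
\sum_\ell|\partial_\ell\bZ|^2\les\kk|\bZ|^2,\qquad|\Delta\bZ|\les\kk|\bZ|,\qquad|\Delta\cE|\les\kk\cE .
\end{equation}

We also need
\begin{equation}\label{N4}
\Big|\sum_\ell(\partial_\ell\bZ)[F_\ell]\Big|\les\kk^2\Big(\sum_\ell\|F_\ell\|^2\Big)^{\frac12}.
\end{equation}
Let $\ind_K$ act on $L^2_{\ld,x}$ as the analogous spectral projection of $-i\dx+\ld[\s,\cdot\,]$.
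Applying \eqref{Bes} to each Fourier coefficient shows that \eqref{N1} holds on this space
with $[\be_\ell,\cdot\,]$ in place of $\cQ_\ell$. Furthermore,
\begin{equation}\label{N5}
|\ind_K\bZ[w]|\les\kk K^{-\frac12}\|w\|.
\end{equation}
For $K=\kk$, and for the components $\sT$ and $\ta_\z$, this is contained in
\eqref{T1}--\eqref{T3}. For the remaining component, \eqref{R} gives
$\bv_\z=(2\z-i\s\dx)^{-1}(\bw-2i\ta_\z\s\bu)$. The contribution of $\bw$ is $O(K^{-1/2}\|w\|)$ by
Plancherel's theorem. That of $\ta_\z\s\bu$ is bounded by Lemma~\ref{LEM:form} and \eqref{T3}.
Now pair the sum in \eqref{N4} with a unit vector, move $\cG\cQ_\ell$ and
$\G_\z[\be_\ell,\cdot\,]$ onto that vector, and insert $\sum_K\ind_K$. Then \eqref{N1},
\eqref{N5}, and Cauchy--Schwarz in $\ell$ give \eqref{N4}, because
$\sum_K\kk K^{-1/2}\min(K,e^\kk)^{1/2}\les\kk^2$.

\medskip\noindent
\textbf{Step 4: It\^o's formula.} Let $\cE(\cdot,\cdot)$ be the polarization of $\cE$. The drift
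of $\cE_u(w)$ is the sum of the Hamiltonian derivative estimated in \eqref{E3} and
\[\tfrac12(\Delta\cE)(w)+2\cE(w,f)+\sum_\ell\cE(F_\ell)+2\sum_\ell(\partial_\ell\cE)(w,F_\ell).\]
By the tameness of $\cA$, \eqref{N3}, \eqref{N4}, and \eqref{E1}, the last sum is
$O(\kk^2\cE(w)^{1/2}(\sum\|F_\ell\|^2)^{1/2})$. The other terms are controlled by \eqref{N3}
and \eqref{E1}. This gives \eqref{E2}.
\end{proof}

\section{Proof of Theorem \ref{THM:1}}\label{SEC:THM}

Write $d_T(u,u')=\E[1\wedge\|u-u'\|_{C_TH^{-1}}]$. We begin with a result on a short
deterministic time interval.

\begin{proposition}\label{PROP:loc}
There is $T_1=T_1(S)>0$ such that the following holds if $T\le T_1$, $a+T\le S$, $u_0$ has
law $\mu_a$, and $(u_0,u_0')$ is independent of $(W(t))_{t\ge0}$.

\noindent
\textup{(i)} If $N\le N'\le eN$, then $d_T(u_N[u_0],u_{N'}[u_0])\les N^{-\dl}$.

\noindent
\textup{(ii)} If $\|u_0-u_0'\|_{H^{-1}}\le N^{-3}$ almost surely, then
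$d_T(u_N[u_0],u_N[u_0'])\les N^{-\dl}$.
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Set
\[\kk=4\eps_0^{-1}A_0\log N,\qquad K=N^{\frac1{10}}.\]
For $0\le r\le1$, let $\phi=\phi_{Ne^r}$ and $\phi'=\partial_r\phi=\phi-\phi^3$. Let
$u=u^r=u_{Ne^r}$, extended to negative times by \eqref{neg}. Let $\tau$ be the first time
$t\ge-a$ at which $\sup_r\|u^r(t)\|_{(N)}^2\ge2A_0\log N$, or $T$ if this is smaller. Up to
time $\tau$, all the $u^r$ exist and depend smoothly on $r$, and $w=\partial_ru$ satisfies
\[dw=\ind_{t>0}\,\cL_uw\,dt+\phi'dW,\qquad w(-a)=0 .\]
With $\G=\G_{iK}$, put $X=\G\bw=i(\bv+\ta)\s$. Thus $\ta=\ta[\bv]$ in this proof.

\medskip\noindent
\textbf{Step 1: Moment bounds.} We claim that, if $T_1$ is small, then uniformly in $r$,
\begin{equation}\label{mom}
\Big\|\sup_{-a\le t\le\tau}\|w\|\Big\|_{L^{3/2}(\Omega)}\les N^{\frac12+\dl},\qquad
\Big\|\sup_{0\le t\le\tau}\|\bv\|\Big\|_{L^{3/2}(\Omega)}\les N^{-\frac12+\dl}.
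\end{equation}
Multiply $\phi$ and $\phi'$ by $e^{\eps\dx^2}$ with $0<\eps\le N^{-2}$, and stop when
$\|u\|_{(N)}^2$ reaches $3A_0\log N$. By the $L^2$ theory, the continuity of $\G$ in $u$, and
Fatou's lemma, it suffices to prove \eqref{mom} for these stopped processes, uniformly in
$\eps$. They are smooth in $x$, and \eqref{small}, \eqref{C}, and $\|u\|^2\le\kk N$ hold.

Let $\be_\ell'$ be the matrix associated with $\phi'e_\ell$. By It\^o's formula, $dX$ is the
sum of a Hamiltonian part, which is present only for $t>0$, and
\[\sum_\ell H_\ell\,d\beta_\ell+\G\sum_\ell[\be_\ell,H_\ell]\,dt,\qquad
H_\ell=\G[\be_\ell,X]+\G\be_\ell' .\]
The terms that do not contain $X$ satisfy
\begin{equation}\label{src}
\sum_\ell\|\G\be_\ell'\|^2+\Big\|\sum_\ell[\be_\ell,\G\be_\ell']\Big\|_{L^1}^2
\les\frac1N+\frac{(K+\|u\|)^2}{N^2}\les\frac\kk N .
\end{equation}
To see this, note that the last assertion of Lemma~\ref{LEM:Gamma} shows that
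$\G(x,\cdot)$ has a bounded jump at $y=x$, and that $|\partial_y\G(x,y)|\les K+|u(y)|$
elsewhere. The symbol of $\phi'$ is $O(\min(|n|/N,N/|n|))$, so Plancherel's theorem bounds the
first term. The entries of the second term are linear combinations of those of
$\int\cC_1(x-y)\G(x,y)dy$, where $\cC_1$ is the kernel of $\phi\phi'$. This kernel is even and
has mean zero. Moreover, $\int_{-1/2}^{1/2}|x\,\cC_1(x)|dx\les N^{-1}$, because the kernel of
$\phi_N^2$ is the periodization of $\frac N2e^{-N|x|}$. On each side of $y=x$ we may thus
subtract the one-sided limit of $\G(x,\cdot)$, and \eqref{src} follows.

For $t<0$, \eqref{N2} and \eqref{src} show that the drift of $\|X\|^2$ is $O(\|X\|^2+\kk/N)$.
Hence $\E\|X(0)\|^2\les\kk/N$ for the stopped process. For $t>0$, Lemma~\ref{LEM:rec} gives
$d\bv=(\cL_u\bv+f)dt+\sum F_\ell d\beta_\ell$. Only $\G^\od$ occurs as the outer operator in
$f$ and $F_\ell$. So \eqref{Gamker}, \eqref{Bes}, \eqref{N2}, and \eqref{src} give
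\[\|f\|^2+\sum_\ell\|F_\ell\|^2\les\frac\kk K\big(\|\bv\|^2+\|\ta\|^2\big)+\frac\kk N .\]
Apply Proposition~\ref{PROP:E} to the two Hermitian parts of $\bv$, and let $\cE(\bv)$ be
the sum of the two functionals. Since $K\gg\kk^4$, the term containing $\|\ta\|^2$ is
absorbed by the negative term in \eqref{E2}, and the term containing $\|\bv\|^2$ is
$O(\kk\cE(\bv))$ by \eqref{E1}. We also apply Proposition~\ref{PROP:E} to $w$, for which
$\sum\|\phi'e_\ell\|^2\les N$. It follows that
\[e^{-C\kk t}\big(\cE(\bv)+\kk^3N^{-1}\big)\qquad\text{and}\qquad e^{-C\kk t}\big(\cE(w)+\kk^2N\big)\]
are nonnegative local supermartingales for $t\ge0$. Any such process $M$ satisfies
$P(\sup M>x)\le x^{-1}\E M(0)$, and hence $\|\sup M\|_{L^{3/4}(\Omega)}\les\E M(0)$. Since
$\kk$ is a constant multiple of $\log N$, we can choose $T_1$ independently of $N$ so that
$e^{C\kk T_1}\le N^\dl$. Then \eqref{mom} follows from \eqref{E1}, together with Doob's
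inequality for $w$ at negative times.

\medskip\noindent
\textbf{Step 2: Removing the stopping time.} Call $r$ good if $u^r(t)$ is good for all
$t\in[-a,T]$. By Lemma~\ref{LEM:good}, \eqref{mom}, Fubini's theorem, and Markov's inequality,
the following hold outside an event of probability $O(N^{-\dl})$. The values $r=0$ and
$r=\log(N'/N)$ are good, the values of $r$ that are not good have measure at most $N^{-30}$, and
\begin{equation}\label{ev}
\int_0^1\sup_{t\le\tau}\|w\|^{\frac32}dr\le N^{\frac32},\qquad
\int_0^1\sup_{0\le t\le\tau}\|\bv\|\,dr\le N^{-\frac12+2\dl}.
\end{equation}
We work on this event. For $t\le\tau$ we have $\|u^r-u^{r'}\|\le N|r-r'|^{1/3}$, so every
$u^r(t)$ is within $O(N^{-9})$ in $L^2$ of a good function. Since
$\|\cdot\|_{(N)}\le2\|\cdot\|$, it follows that $\tau=T$.

\medskip\noindent
\textbf{Step 3: From $\bv$ to $u$.} Fix $t\in[0,T]$ and a good $r$. By \eqref{R},
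\begin{equation}\label{wv}
\begin{aligned}
\ft w(m)&=(2\pi m+2iK)\ft v_{12}(m)+2i\sum_{k'}\ft\ta(k')\ft u(m-k'),\\
\cj{\ft w(m)}&=(2\pi m+2iK)\ft v_{21}(-m)-2i\sum_{k'}\ft\ta(k')\cj{\ft u(m+k')}.
\end{aligned}
\end{equation}
We have $\|\dx\ta\|_{L^{4/3}}\les\|u\|_{L^4}\|\bv\|$, so the Hausdorff--Young inequality gives
\begin{equation}\label{th}
\sum_k|\ft\ta(k)|+K^{\frac14}\sum_{|k|>K}|\ft\ta(k)|\les N^{\frac12+\dl}\|\bv\| .
\end{equation}
This does not make the low frequencies of $\ta$ small. However, they are close to
derivatives in $r$ of small quantities. For $0<|k|\le K$,
\[2\pi ik\,\ft\ta(k)=\sum_m\big(\cj{\ft u(m)}\,\ft v_{12}(m+k)+\ft u(m+k)\ft v_{21}(-m)\big),\]
and the terms with $|m|\le\sqrt N$ contribute $O(N^{1/4+\dl}\|\bv\|)$. Inserting \eqref{wv} into
$\partial_rq_{k,0}$, we recover the terms with $|m|>\sqrt N$, up to an error
\[O\big(KN^{\dl-\frac14}\|\bv\|\big)+2i\sum_{k'}\ft\ta(k')\big(q_{k-k',0}-q_{k,k'}\big).\]
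Hence, by \eqref{good} and \eqref{th},
\begin{equation}\label{qth}
|\partial_rq_{k,0}-2\pi ik\,\ft\ta(k)|\les N^{\frac14+2\dl}\|\bv\| .
\end{equation}
For $|n|\le K$ and every $r$, define
\[y_n=\ft u(n)-\sum_{0<|k|\le K}\frac{q_{k,0}}{\pi k}\,\ft u(n-k).\]
For good $r$ we have $|y_n-\ft u(n)|\les N^{-1/4+3\dl}$. Moreover, \eqref{wv} and \eqref{th} give
$|\ft w(m)|\les N^{1/2+2\dl}\|\bv\|$ for $|m|\le2K$. Combining this with
\eqref{wv}--\eqref{qth}, we obtain
\[|\partial_ry_n|\les\big(K+K^{-\frac14}N^{\frac12+2\dl}+N^{\frac14+4\dl}\big)\|\bv\|
\les N^{\frac12-\frac1{40}+2\dl}\|\bv\| .\]
For the other $r$ we use $|\partial_ry_n|\les(1+\|u\|^2)\|w\|\les\kk N\|w\|$. By \eqref{ev} and
H\"older's inequality, they contribute $O(\kk N^{-8})$ to the integral in $r$. Integrating,
we find
\[|\ft u_{N'}(t,n)-\ft u_N(t,n)|\les N^{-\frac1{40}+4\dl}\le N^{-\frac1{50}}
\qquad(|n|\le K,\ 0\le t\le T).\]
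By \eqref{good}, the frequencies $|n|>K$ contribute $O(N^\dl K^{-1/2})$ to the $H^{-1}$-norm.
This proves (i).

For (ii), take $u^r=u_N[u_0+r(u_0'-u_0)]$ on $[0,T]$, and define $\tau$ and $w$ as before. Now
$\dt w=\cL_uw$ and $\|w(0)\|\les N^{-2}$. Smoothing the data and the noise, and using
Proposition~\ref{PROP:E} as in Step~1, we get $\E\sup_{t\le\tau}\|w\|\les N^{-2+\dl}$. So,
outside an event of probability $O(N^{-\dl})$, the value $r=0$ is good and
$\|u^r-u^0\|\le N^{-1}$ for all $r$ and all $t\le\tau$. As in Step~2, this forces $\tau=T$, and
(ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:1}]
Let $T$ be arbitrary and take $S\ge a+T$. We claim that there is $\gamma>0$ with the
following property. Let $0<\eps\le1$, let $u_0,u_0'$ have law $\mu_a$ and be jointly
independent of $W$, and suppose that $\E[1\wedge\|u_0-u_0'\|_{H^{-1}}]\le\eps$. Then
\begin{equation}\label{glob}
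d_T\big(u_N[u_0],u_{N'}[u_0']\big)\les\eps^\gamma\qquad\text{for all }N,N'\ge\eps^{-1}.
\end{equation}

First let $T\le T_1$, and put $N_0=\eps^{-1/6}$. Summing Proposition~\ref{PROP:loc}\,(i) along a
geometric sequence, we may replace both $N$ and $N'$ by $N_0$, with an error $O(N_0^{-\dl})$.
The event $\{\|u_0-u_0'\|_{H^{-1}}>N_0^{-3}\}$ has probability at most $\eps^{1/2}$. Replacing
$u_0'$ by $u_0$ on this event and using Proposition~\ref{PROP:loc}\,(ii), we obtain
\eqref{glob} with $\gamma=\dl/6$.

To continue beyond $T_1$, put $u_1=\phi_N^{-1}u_N[u_0](T_1)$ and
$u_1'=\phi_{N'}^{-1}u_{N'}[u_0'](T_1)$. After time $T_1$, the two solutions are $u_N[u_1]$ and
$u_{N'}[u_1']$, driven by the shifted noise, which is independent of $(u_1,u_1')$. By
Lemma~\ref{LEM:law}, after enlarging the probability space we can modify $u_1$ and $u_1'$ on
an event of probability $O(\eps^{1/4})$ so that both have law $\mu_{a+T_1}$ and this
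independence is kept. Under that law, $\E\|(1-\phi_N)u_1\|_{H^{-1}}^2\les N^{-1}$. Hence
$\E[1\wedge\|u_1-u_1'\|_{H^{-1}}]\les\eps^{\dl/6}$, and the previous step applies again. Since
$T_1$ depends only on $S$, finitely many steps give \eqref{glob}.

By Lemma~\ref{LEM:good}, $\|u_N\|_{C_TH^{-1/2}}\les\sqrt{\log N}$ outside an event of probability
$O(N^{-60})$. By interpolation, \eqref{glob} therefore holds with $H^s$ in place of $H^{-1}$,
and with a smaller $\gamma$, provided that $\eps^{-1}\le N,N'\le e\eps^{-1}$. Taking $u_0'=u_0$
and summing along a geometric sequence, we see that $u_N$ is Cauchy in probability in
$C_TH^s$, with a polynomial rate. The limit $u$ is continuous and adapted, and it satisfies
(i); almost sure convergence follows from the Borel--Cantelli lemma. Part (ii) follows from
(i) and the $H^s$ version of \eqref{glob} with $N=N'=\eps^{-1}$.

Finally, Lemma~\ref{LEM:law} and (i) show that $u(t)$ has law $\mu_{a+t}$, and that
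$\phi_N^{-1}u_N(t)\to u(t)$ in probability in $H^{-1}$. Apply \eqref{glob}, with the shifted
noise, to $u(t)$ and to the modification of $\phi_N^{-1}u_N(t)$ described above. It shows that
$u_N(t+\cdot)-u_N[u(t)]\to0$ in probability, which is the flow property in (iii).
\end{proof}

\end{document}
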